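\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\EE{{\mathcal E}}\def\FF{{\mathcal F}}\def\KK{{\mathcal K}}\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}\def\cJ{{\mathcal J}}\def\cO{{\mathcal O}}\def\cW{{\mathcal W}}
\def\fn{{\mathfrak n}}\def\fo{{\mathfrak o}}\def\fm{{\mathfrak m}}\def\fS{{\mathfrak S}}
\def\one{{\mathbf 1}}
\def\Sel{{\rm Sel}}\def\PGL{{\rm PGL}}\def\SO{{\rm SO}}\def\Cl{{\rm Cl}}\def\Vol{{\rm Vol}}
\def\ind{{\rm ind}}\def\Ind{{\rm Ind}}\def\Orb{{\rm Orb}}\def\Disc{{\rm Disc}}\def\sk{{\rm sk}}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A negative secondary term in the first moment of $|\Sel_2(E)|$,\\ with error $O(X^{2/3+\epsilon})$}
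\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shankar and Taniguchi wrote the sum of $|\Sel_2(E)|$, over elliptic curves of height less than $X$, as a primary term of order $X^{5/6}$, an undetermined multiple of $X^{3/4}$, and an error $O(X^{3/4-1/3804+\epsilon})$. We lower the error to $O(X^{2/3+\epsilon})$. We also evaluate the coefficient of $X^{3/4}$, as a series of central values of quadratic Dirichlet $L$-functions, and prove that it is negative.
\end{abstract}

\tableofcontents

\section{Introduction}

Bhargava and Shankar \cite{BS} proved that the $2$-Selmer groups of elliptic curves over $\Q$, ordered by height, have average size $3$, in agreement with the model of Poonen and Rains \cite{PR}. Computed averages are well below this limit. For the complete list of curves of height up to $2.7\cdot10^{10}$, Balakrishnan, Ho, Kaplan, Spicer, Stein and Weigandt \cite{BHKSSW} found the value $2.6656$. Shankar and Taniguchi \cite{ST} proposed that a secondary term accounts for the gap.

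To state their result, write $E_{AB}$ for the curve $y^2=x^3+Ax+B$, with height $H(E_{AB}):=\max\{4|A|^3,27B^2\}$. Let $\EE_X^\pm$ be the set of $E_{AB}$ of height less than $X$ and discriminant of sign $\pm$, where $A,B\in\Z$ and no prime satisfies both $p^4\mid A$ and $p^6\mid B$. By \cite[Theorem 1]{ST}, the sum of $|\Sel_2(E)|-3$ over $\EE_X^\pm$ equals $C^\pm X^{3/4}+O_\epsilon(X^{3/4-1/3804+\epsilon})$ for some constants $C^\pm$. We know of no later improvement. The constants are defined there by analytic continuation, and their evaluation is left open; in particular, they are not shown to be nonzero. Our main result is the following.

\begin{Theorem}\label{T1}
We have
\[
\sum_{E\in\EE_X^\pm}|\Sel_2(E)|=3\sum_{E\in\EE_X^\pm}1+C^\pm X^{3/4}+O_\epsilon(X^{2/3+\epsilon}),
\]
and both $C^+$ and $C^-$ are strictly negative.
\end{Theorem}

\noindent The saving over the secondary term thus grows from $1/3804$ to $1/12$. The exponent $2/3$ is the one obtained in \cite[Theorem 2]{ST} for the count of irreducible integral binary quartic forms, before any sieve is applied. It also marks the edge of the region to which Yukie \cite{Yukie} continued the corresponding zeta integral. We do not claim that it is the true order of the error.

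Our second result gives the constants. For $p\geq5$, put $r=1/p$ and
\begin{align*}
\alpha_p&:=\frac{1-r}{1-r^9}\Bigl(\frac{r^2}4+\frac{r^2}{4(1+r)^2}+\frac{r^3}2+\frac{r^5+r^6}4+\frac{r^8}2\Bigr),\\
\beta_p&:=\frac{1-r}{1-r^9}\Bigl(\frac{r^2}{2(1+r)}+\frac{r^3}2+\frac38(r^4+r^5+r^6)+\frac{r^7}2+r^9\Bigr).
\end{align*}
Put also $\alpha_2:=\frac{5629}{36792}$, $\beta_2:=-\frac{430}{1533}$, $\alpha_3:=\frac{226393}{5668416}$ and $\beta_3:=\frac{1505}{29523}$. Throughout, $D$ is $1$ or a fundamental discriminant, and $\chi_D$ is its quadratic character. Writing $x_p=\chi_D(p)p^{-1/2}$, define
\[
\kappa_p(D):=\begin{cases}
(1-x_p)\bigl(1+\frac1p-\alpha_p+x_p(1+\frac1p-\beta_p)\bigr)&\text{if $p$ is odd and }p\nmid D,\\
(1-x_2)\bigl(\frac32-\alpha_2+(\frac12+x_2)(\frac32-\beta_2)\bigr)&\text{if $p=2$ and }2\nmid D,\\
\frac34-\alpha_2+\frac12\beta_2&\text{if $p=2$ and }4\parallel D,\\
\alpha_p&\text{otherwise.}
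\end{cases}
\]
Finally, with $\Sigma_\infty^\pm:=\{(A,B)\in\R^2:H(E_{AB})<1,\ \pm\Delta(E_{AB})>0\}$, set
\[
\fS^\pm:=\sum_{\pm D>0}L(\tfrac12,\chi_D)\prod_p\kappa_p(D),\qquad
\Omega^\pm:=\int_{\Sigma^\pm_\infty}\int_{x^3+Ax+B>0}\frac{dx}{\sqrt{x^3+Ax+B}}\,dA\,dB.
\]

\begin{Theorem}\label{T2}
The series $\fS^\pm$ converge absolutely, and
\[
C^+=\frac{\Omega^+}{8\zeta(9)}\,(3\fS^++\fS^-),\qquad C^-=\frac{\Omega^-}{2\zeta(9)}\,\fS^+.
\]
\end{Theorem}

\noindent A rough numerical evaluation, which is not certified and is used in no proof, gives $C^+\approx-0.2$ and $C^-\approx-1.0$. The two terms then give an average of about $3-2.5X^{-1/12}$. At $X=2.7\cdot10^{10}$ this is $2.66$, close to the computed value above.

\subsubsection*{Outline of the proofs}

Selmer elements are rational orbits of locally soluble binary quartic forms. In \cite{BS,ST}, each rational orbit is counted by giving equal weight to the integral orbits inside it. This weight is not periodic. It is approximated in \cite{ST} by functions modulo $n^2$, and these can be summed only for $n$ slightly beyond $X^{1/12}$.

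We use a different weight, which takes both signs. The nodes of the Bruhat--Tits tree at which a form is integral make up a finite subtree; compare \cite[\S5.2]{ST}, and see \cite{Sadek} for counts of minimal models. A rational orbit can therefore be counted as the number of nodes minus the number of edges, which is the device behind Kottwitz's Euler--Poincar\'e functions \cite{Kottwitz}. Insoluble orbits are removed by similar terms attached to paths; the analysis modulo $p$ behind this is classical \cite{BSD,BCF}. A term of conductor $n$ is then built from cosets of lattices that behave, for counting purposes, as if their period were $n$ rather than $n^2$. The slicing method of \cite{BST}, which was applied to quartic forms in \cite[\S4]{ST}, handles these terms for all $n\ll X^{1/6}$. No exponential sums are needed.

Terms with larger $n$ only involve curves of large index. Here the index $\ind(E_{AB})$ is that of $\Z[x]/(x^3+Ax+B)$ in its integral closure. These terms are controlled by a slightly stronger form of the next estimate.

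\begin{Theorem}\label{T3}
For $M\geq1$, the sum of $|\Sel_2(E)|$ over all $E\in\EE_X^\pm$ with $E(\Q)[2]=0$ and $\ind(E)\geq M$ is $O_\epsilon(X^{5/6+\epsilon}/M)$.
\end{Theorem}

\noindent This follows quickly from a class group bound of Shankar, Shankar and Wang \cite{SSW}, who used it in the same way for curves ordered by conductor. Since we count rational rather than integral orbits, the term $X^{11/15}$ of \cite[Theorem 3]{ST} does not arise.

To find $C^\pm$, we expand the secondary term in quadratic characters. Each character contributes an Euler product. Kramer's description of local norm groups \cite{Kramer} turns its factors into averages of ratios of periods, and we compute these with Tate's algorithm. Related local averages occur in work of Paterson \cite{Paterson}.

Section \ref{s:cong} states a version of the results with congruence conditions, and \S\ref{s:param} recalls the facts we need about quartic forms. The weights are constructed in \S\ref{s:local} and summed in \S\ref{s:slice}. Theorem \ref{T3} is proved in \S\ref{s:unif}, and the other theorems in \S\ref{s:proofs}. The appendix computes the Euler factors.

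\section{The result for congruence families}\label{s:cong}

For each prime $p$, let $\Sigma_p$ be a compact open subset of $\Z_p^2\setminus(p^4\Z_p\times p^6\Z_p)$, equal to this whole set for $p$ outside a finite set $S$. Let $\Sigma_\infty=\Sigma_\infty^\pm$, and let $\EE_X(\Sigma)$ consist of the $E_{AB}\in\EE_X^\pm$ with $(A,B)\in\Sigma_p$ for all $p$. We enlarge $S$ to contain all primes below a suitable absolute constant. Implied constants may depend on $\Sigma$ and $\epsilon$, and we always write $Y:=X^{1/6}$.

Let $F=\Q_v$ be a completion of $\Q$, let $E=E_{AB}$ be defined over $F$, and let $\eta\in F^\times$. Put $E^\eta:=E_{\eta^2A,\eta^3B}$, and let $N_\eta\subset E^\eta(F)$ be the image of the trace map from $E^\eta(F(\sqrt\eta))$. Thus $N_\eta=E^\eta(F)$ if $\eta$ is a square. With $(\,,\,)_v$ the Hilbert symbol, define
\[
\varpi_\eta(E):=|\eta|_v^{1/2}\int_{N_\eta}\Bigl|\frac{dx}{2y}\Bigr|_v,\qquad
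\lambda_v(D):=\frac12\sum_{\eta\in F^\times/F^{\times2}}(D,\eta)_v\int_{\Sigma_v}\varpi_\eta(E_{AB})\,dA\,dB.
\]

\begin{Theorem}\label{T4}
We have
\[
\sum_{E\in\EE_X(\Sigma)}|\Sel_2(E)|=3\,\#\EE_X(\Sigma)+C(\Sigma)X^{3/4}+O(X^{2/3+\epsilon}),
\]
where $C(\Sigma)$ is given by the absolutely convergent expression
\[
C(\Sigma)=\frac12\sum_D\lambda_\infty(D)L(\tfrac12,\chi_D)\prod_p\bigl(1-\chi_D(p)p^{-1/2}\bigr)\lambda_p(D).
\]
\end{Theorem}

\section{Parametrization results}\label{s:param}

Let $V$ be the space of forms $f=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$. The group $G=\PGL_2$ acts on it by $\gamma\cdot f(x,y)=f((x,y)\gamma)/\det(\gamma)^2$, with invariants
\[
I=12ae-3bd+c^2,\qquad J=72ace+9bcd-27ad^2-27b^2e-2c^3,\qquad\Delta=(4I^3-J^2)/27.
\]
Put $A(f):=-I/48$ and $B(f):=-J/1728$. When $\Delta(f)\neq0$, let $E_f:=E_{A(f),B(f)}$. For instance, $4y(x^3+Axy^2+By^3)$ gives $E_{AB}$. We call $f$ \emph{soluble} over a field $F$ if $z^2=f(x,y)$ has a solution in $F$ with $(x,y)\ne(0,0)$.

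Let $dg$ be the Haar measure on $G(\Q_v)$ given by a generator of the invariant top degree differentials over $\Z$. Then $G(\Z_p)$ has volume $1-p^{-2}$, and $G(\Z)\backslash G(\R)$ has volume $2\zeta(2)$. The following facts are in \cite[\S3]{BS}; for (c), see \cite[Lemmas 3--5]{BSD} or \cite[Theorem 3.4]{CFS}.

\begin{theorem}\label{param}
Let $F$ have characteristic $0$, and let $E=E_{AB}$ be an elliptic curve over $F$.
\begin{itemize}
\item[\rm(a)] The $G(F)$-orbits of forms with $E_f=E$ have stabilizer $E(F)[2]$ and inject into $H^1(F,E[2])$. The soluble orbits map onto the Kummer image of $E(F)/2E(F)$. The forms with a linear factor make up the orbit of the identity.
\item[\rm(b)] If $F=\Q$, the everywhere locally soluble orbits map onto $\Sel_2(E)$.
\item[\rm(c)] If $F=\Q_p$ and $A,B\in\Z_p$, then every soluble orbit meets $V(\Z_p)$.
\item[\rm(d)] There is $\cJ\in\Q^\times$ such that, for $F=\Q_v$ and every integrable $\phi$,
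\[
\int_{V(F)}\phi(f)\,df=|\cJ|_v\int_{F^2}\frac1{|E_{AB}(F)[2]|}\sum_{\substack{f\in G(F)\backslash V(F)\\E_f=E_{AB}}}\int_{G(F)}\phi(g\cdot f)\,dg\,dA\,dB.
\]
\end{itemize}
\end{theorem}

We also use the formula $[E(\Q_v):2E(\Q_v)]=|E(\Q_v)[2]|/|2|_v$. Let $\varphi_v$ be the characteristic function of the soluble $f\in V(\Q_v)$ with $\Delta(f)\neq0$ and $(A(f),B(f))\in\Sigma_v$.

The cubic resolvent of $f$ is
\[
R_f(t):=t^3+ct^2+c_1t+c_0,\qquad c_1=bd-4ae,\quad c_0=ad^2+b^2e-4ace.
\]
It has discriminant $\Delta(f)$, and $27R_f((t-c)/3)=t^3-3It-J$. We call $f\in V(\Q)$ \emph{generic} if $f$ has no linear factor and $R_f$ is irreducible. Generic forms have $a\neq0$ and trivial stabilizer.

For $f$ over $\Z$ or $\Z_p$ with $\Delta(f)\ne0$, let $\ind(f)$ be the index of the cubic ring defined by $R_f$ in its integral closure. It depends only on $I$ and $J$, and its square divides $\Delta(f)$. We have
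\begin{equation}\label{index}
\ind(pf)=p^3\ind(f),\qquad\text{and}\qquad p^k\mid c_1,\ p^{2k}\mid c_0\ \Longrightarrow\ p^k\mid\ind(f).
\end{equation}
The implication holds because $(t^2+ct)/p^k$ is then integral.

\section{Constructing the local weights}\label{s:local}

In this section we fix $p$ and find functions on $V(\Z_p)$ whose sums along rational orbits give $\varphi_p$.

\subsection{The subtree attached to a quartic form}

Let $\KK=G(\Z_p)$. The nodes of the Bruhat--Tits tree are the cosets $\fn=\KK\gamma$ in $G(\Q_p)$. For $f\in V(\Q_p)$, put $f_\fn:=\gamma\cdot f$, which is well defined up to $\KK$. Let $v(f)$ be the least valuation of a coefficient of $f$, and define
\[
T_f:=\{\fn:v(f_\fn)\geq0\},\qquad\mu(f)=\mu_p(f):=\sup_\fn v(f_\fn).
\]
The group $G(\Q_p)$ acts transitively on oriented paths of length $k$. One such path is $\sigma_k=(\fo_0,\dots,\fo_k)$, where $\fo_i=\KK\,{\rm diag}(p^i,1)$, and along it
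\begin{equation}\label{apartment}
f_{\fo_i}=(p^{2i}a,\ p^ib,\ c,\ p^{-i}d,\ p^{-2i}e).
\end{equation}
Hence $v(f_\fn)$ is concave along paths and changes by at most $2$ along an edge. In particular, $T_f$ is connected. The neighbors of $\fn\in T_f$ are indexed by $\P^1(\F_p)$, and only multiple roots of $f_\fn$ modulo $p$ can give neighbors in $T_f$. The forms with $\sigma_k\subset T_f$ make up the lattice
\[
L_k:=\{f\in V(\Z_p):p^k\mid d,\ p^{2k}\mid e\}.
\]

\begin{lemma}\label{width}
Let $f\in V(\Z_p)$ with $\Delta(f)\neq0$. Then $T_f$ has finite diameter $k$, and $p^k\mid\ind(f)$. Every node of $T_f$ is within distance $\mu(f)$ of any path of length $k$ in $T_f$. Consequently $|T_f|\leq3(k+1)p^{\mu(f)}$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{index}. Suppose a node of $T_f$ has distance $i\geq1$ from a longest path, and let $\fn$ be the nearest node on that path. By maximality, $T_f$ contains three paths of length $i$ leaving $\fn$ in different directions. After a change of basis, $f_\fn$ modulo $p^i$ is then divisible by each of $x^2$, $y^2$ and $(x-y)^2$. So it vanishes, and $i\leq\mu(f)$.
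\end{proof}

Call $\fn\in T_f$ a \emph{witness} if $f_\fn$ takes a value in $\Z_p^{\times2}$ on $\Z_p^2$, or has a simple root in $\P^1(\F_p)$. This depends only on $f_\fn$ modulo $p$, or modulo $8$ when $p=2$.

\begin{lemma}\label{witness}
If $\Delta(f)\neq0$ and $T_f\neq\emptyset$, then $f$ is soluble if and only if $T_f$ contains a witness.
\end{lemma}

\begin{proof}
A witness gives a solution, by Hensel's lemma in the second case. Conversely, let $f$ be soluble. We may assume that $f$ is integral and that $f(0,1)$ is a square, possibly zero. Replace $f$ by $f_{\fo_i}$, where $i$ is maximal with $\fo_i\in T_f$. Then $e$ is still a square, and $f\notin L_1$. Either $e$ is a unit, or $p^2\mid e$ and $p\nmid d$. In both cases we have a witness.
\end{proof}

\subsection{Decomposing the weight into blocks}

Let $\KK_k\subset\KK$ be the stabilizer of $\sigma_k$. For a $\KK_k$-invariant function $\theta$ supported on $L_k$, and a $\KK$-invariant function $\psi$ supported on $V(\Z_p)$, put
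\[
\Ind_k\theta(f):=\sum_{\gamma\in\KK_k\backslash\KK}\theta(\gamma\cdot f),\qquad\Orb(\psi,f):=\sum_{\fn}\psi(f_\fn).
\]
Thus $\Orb(\Ind_k\theta,f)$ is a sum over the oriented paths of length $k$ in $T_f$.

A \emph{block of type $(k,j)$} is a function $\psi=\Ind_k\theta$, together with an expression of $\theta$ as a finite linear combination of characteristic functions of cosets $f_0+L$. Here $f_0\in L_k$, and $L$ is an open subgroup of $p^jL_k$ that may depend on the coset. Let $N_\psi$ be the sum of the absolute values of the coefficients. The \emph{level} of $\psi$ is $k+j$, and its \emph{mass} is
\[
\fm(\psi):=N_\psi\,p^{-k-4j}.
\]

\begin{proposition}\label{blocks}
For each $p$ there is a set $\cB_p$ of blocks, with $O(1)$ blocks of each level, that has the following properties.
\begin{itemize}
\item[\rm(a)] If $\Delta(f)\neq0$, then $\sum_{\psi}\Orb(\psi,f)=\varphi_p(f)$ and $\sum_\psi\Orb(|\psi|,f)\leq5|T_f|$.
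\item[\rm(b)] We have $|\psi(f)|\leq p^{v(f)}$ for all nonzero $f\in V(\Z_p)$.
\item[\rm(c)] If $\psi$ has level $l$ and $\psi(f)\Delta(f)\neq0$, then $p^l\mid C\,\ind(f)$. Here $C$ is a fixed integer composed of primes in $S$.
\item[\rm(d)] The blocks of positive level have total mass $O(1/p)$. For $p\in S$ there are no other blocks, and $j$ is bounded. For $p\notin S$, the only other block is $\one_{V(\Z_p)}$, and every $\theta$ is invariant under scaling by $\Z_p^{\times2}$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Primes in $S$.} For $f\in L_k$ with $\Delta(f)\neq0$, put $\theta_k(f)=0$ unless $T_f$ has diameter $k$. In that case, let $\theta_k(f)$ be $\varphi_p(f)$ divided by the number of oriented paths of length $k$ in $T_f$. By Theorem \ref{param}(c), the functions $\Ind_k\theta_k$ satisfy (a). They take values in $[0,1]$.

Since $p^{2\mu(f)}\mid I$ and $p^{3\mu(f)}\mid J$, we have $\mu\leq\mu_0$ on the support of $\varphi_p$, for some $\mu_0$. Fix $j\geq2\mu_0+3$ so large that the condition $(A(f),B(f))\in\Sigma_p$ on $V(\Z_p)$ is defined modulo $p^j$. Suppose $\theta_k(f)\neq0$ and $h\in p^jL_k$. By Lemma \ref{width}, $v(h_\fn)\geq3$ on $T_f$ and $v(h_\fn)\geq0$ at all adjacent nodes. As $T_{f+h}$ is connected, it equals $T_f$, and it has the same witnesses. So $\theta_k$ extends to a function on $L_k/p^jL_k$. We obtain blocks of type $(k,j)$ and mass at most $p^{j-k}$, and (c) follows from Lemma \ref{width}.

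\medskip\noindent\textbf{Primes outside $S$.} Applying Theorem \ref{param}(c) to $f$ and $f/p^2$ shows that $\varphi_p(f)=1$ exactly when $f$ is soluble and $\mu(f)\in\{0,1\}$. A nonempty finite tree has one more node than it has edges. So the orbit sums of the four blocks
\[
\one_{L_0},\qquad-\tfrac12\Ind_1\one_{L_1},\qquad-\one_{p^2L_0},\qquad\tfrac12\Ind_1\one_{p^2L_1}
\]
add up to the characteristic function of $\mu(f)\in\{0,1\}$. Their types are $(0,0)$, $(1,0)$, $(0,2)$, $(1,2)$, and their masses are at most $1$, $p^{-1}$, $p^{-8}$, $p^{-9}$. Property (c) follows from \eqref{index}. Property (b) holds because a nonzero quartic over $\F_p$ has at most two multiple roots.

It remains to remove the insoluble orbits. If $\mu(f)=0$, then $T_f$ is a path by Lemma \ref{width}. For $i\in\{0,1\}$ and $k\geq0$, let $\theta_{k,i}$ be the characteristic function of those $f$ such that
\[
\mu(f)=i,\qquad T_{f/p^i}=\sigma_k,\qquad T_f\text{ contains no witness.}
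\]
We add the blocks $-\Ind_k\theta_{k,i}$, halved when $k\geq1$ to allow for the two orientations. They are bounded by $1$, and (a) follows from Lemma \ref{witness}. We now find their types and masses, and check (c).

Let $i=1$. By concavity, $T_f$ lies within distance $1$ of $\sigma_k$. So the defining conditions involve only $f_\fn$ modulo $p^2$ on $\sigma_k$, and $f_\fn$ modulo $p$ at adjacent nodes. Thus $\theta_{k,1}$ is a function on $pL_k/p^3L_k$. The block has type $(k,3)$ and mass at most $p^{10-k-12}=p^{-k-2}$. On its support $p^{k+3}\mid\ind(f)$, by \eqref{index}.

Let $i=0$. Since $p$ is large, Weil's bound shows that a quartic over $\F_p$ takes a nonzero square value unless it is a constant times a square. So $f_\fn$ has the latter shape modulo $p$ at each node of $\sigma_k$. For $k\geq1$, write $d=p^kd'$ and $e=p^{2k}e'$. The two ends of $\sigma_k$ then give
\begin{equation}\label{ends}
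b^2\equiv4ac,\qquad d'^2\equiv4ce'\pmod p.
\end{equation}
Hence, for every $k\geq 0$, the support of $\theta_{k,0}$ meets at most $p^3$ classes modulo $pL_k$. Such a class determines the reductions of the $f_\fn$ along $\sigma_k$. In total, these have at most two multiple roots that point away from $\sigma_k$. Within the class, the condition $T_f=\sigma_k$ says that $f$ is not integral at the corresponding neighbors. Integrality at a node is a lattice condition, so inclusion--exclusion uses at most four cosets for each class. The block therefore has type $(k,1)$ and mass at most $4p^{-k-1}$.

Finally, we show that $p^{k+1}\mid\ind(f)$ when $\theta_{k,0}(f)\Delta(f)\neq0$. If $k=0$, pass to an unramified extension and change variables so that $f\equiv cx^2y^2$ or $f\equiv ax^4$ modulo $p$. Then \eqref{index} applies. If $k\geq1$ and $p\nmid c$, use \eqref{ends} and the substitutions $y\mapsto y+sx$ and $x\mapsto x+p^ks'y$ to make $a,b,d',e'$ divisible by $p$. Then \eqref{index} applies again. If $k\geq1$ and $p\mid c$, then $k=1$, since otherwise $v(f_{\fo_1})>0$. Now \eqref{ends} gives $p^2\mid c_1$ and $p^3\mid c_0$, so $t/p$ is integral and $p^3\mid\ind(f)$.
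\end{proof}

A \emph{global block} is a product $\psi=\prod_p\psi_p$, where $\psi_p\in\cB_p$ has type $(k_p,j_p)$ and almost all levels are $0$. Put
\[
m:=\prod_pp^{k_p},\quad q:=\prod_pp^{j_p},\quad n=n(\psi):=mq,\quad N_\psi:=\prod_pN_{\psi_p},\quad\fm(\psi):=\frac{N_\psi}{mq^4}.
\]
We call $n$ the \emph{conductor}. There are $O(n^\epsilon)$ global blocks of conductor $n$, and (d) gives
\begin{equation}\label{mass}
\sum_\psi\fm(\psi)\,n(\psi)^{-\epsilon}\leq\prod_p\bigl(1+O(p^{-1-\epsilon})\bigr)<\infty.
\end{equation}

\section{Secondary terms in the count of forms weighted by a block}\label{s:slice}

In this section we sum global blocks of conductor at most $2Y$ over orbits of bounded height.

\subsection{Preliminaries}

We use the averaging method of \cite[\S\S2.1, 2.3]{BS}. There are bounded semialgebraic fundamental sets for the action of $G(\R)$ on the support of $\varphi_\infty$. Translate them by a bounded, open, semialgebraic, left $\SO_2(\R)$-invariant subset of $G(\R)$, and divide the resulting multiplicities by the volume of that subset and the order of the stabilizer. This gives an $\SO_2(\R)$-invariant function $\Phi$ with
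\[
\int_{G(\R)}\Phi(g^{-1}\cdot f)\,dg=\varphi_\infty(f).
\]
It is a finite linear combination of characteristic functions of bounded semialgebraic sets.

Let $\FF$ be the usual fundamental domain for $G(\Z)\backslash G(\R)$. Up to a right factor in $\SO_2(\R)$, which we suppress, its elements are
\[
g=\begin{pmatrix}1&0\\u&1\end{pmatrix}\begin{pmatrix}\tau^{-1/2}&0\\0&\tau^{1/2}\end{pmatrix},\qquad|u|\leq\tfrac12,\quad u^2+\tau^2\geq1.
\]
Comparing volumes shows that $dg=\pi\tau^{-2}\,du\,d\tau$. We study
\[
\cI(\psi,Y):=\int_\FF\ \sum_{f\in V(\Z),\ a\neq0}\psi(f)\,\Phi(g^{-1}\cdot f/Y)\,dg.
\]
Write $\Orb(\psi,f)=\prod_p\Orb(\psi_p,f)$. Since $G$ has class number one, unfolding shows that the $G(\Q)$-orbit of a generic form $f$ contributes exactly
\begin{equation}\label{unfold}
\varphi_\infty(f/Y)\,\Orb(\psi,f).
\end{equation}

Fix $g\in\FF$. For a real binary form $h$ of degree $i\leq4$, let $\|h\|$ be the Euclidean norm of the coefficient vector of $h((x,y)g^{-1})$. Then $\|h_1h_2\|\asymp\|h_1\|\|h_2\|$, $\|x\|\asymp\tau^{1/2}$ and $\|y\|=\tau^{-1/2}$. The coefficient of $x^{i-l}y^l$ in $h$ is $O(\|h\|\tau^{l-i/2})$. So an integral $h$ with $h(1,0)\neq0$ has $\|h\|\gg\tau^{i/2}$, and
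\begin{equation}\label{box}
\#\{h\text{ integral of degree }i:h(1,0)\neq0,\ \|h\|\leq Z\}\ll Z^{i+1}.
\end{equation}
The forms counted by $\cI(\psi,Y)$ have $\|f\|\ll Y$ and $0<|a|\ll Y/\tau^2$. Thus only $\tau\ll Y^{1/2}$ contributes.

\subsection{Bounding the contribution of nongeneric forms}

\begin{lemma}\label{nongen}
Nongeneric forms contribute $O(Y^{4+\epsilon})$ to $\sum_{n(\psi)\leq2Y}\cI(|\psi|,Y)$.
\end{lemma}

\begin{proof}
We first count integral forms with $a\neq0$ and $\|f\|\leq Z$, uniformly in $g$. Let $\ell$ run over integral linear forms with $\ell(1,0)\neq0$. By \eqref{box}, the forms with a linear factor number $\ll\sum_\ell(Z/\|\ell\|)^4\ll Z^4$. A form with $\Delta=0$ is $\ell^2h$ or $sh^2$, with $h$ quadratic and $s\in\Z$. These number
\[
\ll\sum_\ell(Z/\|\ell\|^2)^3+\sum_{s\geq1}(Z/s)^{3/2}\ll Z^3.
\]
Next suppose $R_f$ has an integer root $t$, so that
\[
(t+c)(t^2-4ae)+bdt+ad^2+b^2e=0.
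\]
Then $t^2-4ae$ divides $(ad^2+b^2e)^2-4aeb^2d^2=(ad^2-b^2e)^2$. If $ad^2\neq b^2e$, each of the $O(Z^4)$ choices of $(a,b,d,e)$ leaves $O(Z^\epsilon)$ choices of $t$, and $t$ determines $c$. If $ad^2=b^2e$, then $(a,b,c,e)$ determines $\pm d$. So there are $O(Z^{4+\epsilon})$ nongeneric forms in all.

Now let $f$ have content $s$ and $\|f\|\ll Y$. By Proposition \ref{blocks}(b) and (c), $\sum_{n(\psi)\leq2Y}|\psi(f)|$ is $O(sY^\epsilon)$ if $\Delta(f)\neq0$, and $O(sY^{1+\epsilon})$ in any case. Take $Z\asymp Y/s$ above, sum over $s$, and integrate over $\FF$.
\end{proof}

\subsection{Slicing}

Let $\nu(\psi)$ be the mean of $\psi$ on $V(\Z)$, and let $\nu_a(\psi)$ be its mean on the forms with leading coefficient $a$. As in \cite{ST}, put $\mathcal D^\pm(\psi,s):=\sum_{a>0}\nu_{\pm a}(\psi)a^{-s}$. The coefficients are periodic, so these series continue meromorphically. Define
\[
M_{5/6}(\psi):=2\zeta(2)\nu(\psi)\int\Phi(f)\,df,\qquad
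M_{3/4}(\psi):=\frac\pi2\sum_\pm\mathcal D^\pm(\psi,\tfrac12)\int_{\pm a>0}\frac{\Phi(f)}{|a|^{1/2}}\,df.
\]

\begin{proposition}\label{count}
For every global block of conductor $n\leq2Y$,
\[
\cI(\psi,Y)=M_{5/6}(\psi)Y^5+M_{3/4}(\psi)Y^{9/2}+O\bigl(\fm(\psi)Y^{4+\epsilon}\bigr).
\]
Moreover, $M_{5/6}(\psi)\ll\fm(\psi)n^{-1+\epsilon}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The lattices.} Let $\Lambda$ run over the sublattices of $\Z x+\Z y$ with cyclic quotient of order $m$. Let $L_\Lambda$ be the span of all products $\ell\ell'h$, with $\ell,\ell'\in\Lambda$ and $h$ an integral quadratic form. It has index $m^3$ in $V(\Z)$. Locally, $\Lambda=\langle x,p^ky\rangle$ gives $L_k$. Hence $\psi=\sum_\Lambda\psi_\Lambda$, where $\psi_\Lambda$ is a combination of cosets $f_0+L$ with $f_0\in L_\Lambda$ and $L\subset qL_\Lambda$, and the absolute values of its coefficients sum to $N_\psi$. There are $O(m^{1+\epsilon})$ lattices $\Lambda$, so $\nu(\psi)\ll m^{1+\epsilon}N_\psi q^{-5}m^{-3}$. This proves the last claim.

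Let $\delta\Z$ be the group of $x$-coefficients of $\Lambda$. The leading coefficients of $L_\Lambda$ form $\delta^2\Z$. A superscript $0$ will denote intersection with the hyperplane $a=0$. Then $L_\Lambda^0$ has index $m^3/\delta^2$ in $V(\Z)^0$, and covolume $\asymp m^3/(\delta\tau)^2$ for $\|\cdot\|$.

Let $\ell_1,\ell_2$ be a reduced basis of $\Lambda$, so that $\|\ell_1\|\leq\|\ell_2\|$ and $\|\ell_1\|\|\ell_2\|\asymp m$. The forms $xy\ell_i\ell_j$ and $y^2\ell_i\ell_j$ lie in $L_\Lambda^0$ and span the hyperplane. Those with $i=1$ span a space of dimension $3$. So the successive minima of $L_\Lambda^0$ satisfy
\begin{equation}\label{minima}
s_3\ll m,\qquad s_4\ll\frac{m^2}{\|\ell_1\|^2},\qquad\frac1{s_1s_2s_3}\asymp\frac{s_4\delta^2\tau^2}{m^3}\ll\frac{\delta^2\tau^2}{m\|\ell_1\|^2}.
\end{equation}

We need two sums over $\Lambda$. By the Hermite normal form, at most $m/\delta$ lattices have a given $\delta\mid m$. Likewise, if $\ell$ is primitive and $s\mid m$, at most $s$ lattices have $\ell_1=s\ell$. By \eqref{box}, the sum of $\|\ell\|^{-2}$ over primitive $\ell$ with $\|\ell\|\ll\sqrt m$ is $O(\tau+\log2m)$, the term $\tau$ coming from $\pm y$. Therefore
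\begin{equation}\label{sums}
\sum_\Lambda\delta^2\ll m^{2+\epsilon},\qquad\sum_\Lambda\|\ell_1\|^{-2}\ll m^\epsilon\tau.
\end{equation}

\medskip\noindent\textbf{Step 2: Counting in a slice.} Davenport's lemma \cite{Dav}, applied in a reduced basis, says the following. Take a semialgebraic set of bounded complexity and diameter $O(Y)$, and a lattice of rank $4$ with minima $s_i'$. Then the number of points of a translate of the lattice in the set is the ratio of volume to covolume, up to $O\bigl(\sum_{i=0}^3Y^i/(s_1'\cdots s_i')\bigr)$.

A nonempty slice of $f_0+L$ with fixed $a$ is a translate of $L^0$, for which $s_i'\geq qs_i$. Also $qs_3\ll n\ll Y$. By \eqref{minima}, the error in one slice of one coset is
\begin{equation}\label{oneslice}
\ll\frac{Y^3}{q^3s_1s_2s_3}\ll\frac{Y^3\delta^2\tau^2}{q^3m\|\ell_1\|^2}.
\end{equation}

We next count the nonempty slices. If $f_0$ has leading coefficient $\delta^2a_0$, they have $a=\delta^2a'$ with $a'\equiv a_0\pmod q$ and $0<|a'|\leq Z$, where $Z\asymp Y/(\delta\tau)^2$. Let $q'\asymp q$ be the part of $q$ prime to $S$. By Proposition \ref{blocks}(d), we may average the expression for $\psi_\Lambda$ over scalings by $w^2$, with $w\in\prod_{p\mid q'}\Z_p^\times$. This does not increase $N_\psi$. Put $q_0=\gcd(a_0,q')$. Only the at most $2Z/q_0$ nonzero multiples of $q_0$ can satisfy $a'\equiv w^2a_0\pmod{q'}$, and each does so for a proportion $O(q^\epsilon q_0/q)$ of the $w$. So a coset has $O(q^{\epsilon-1}Z)$ nonempty slices on average.

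Multiplying this by \eqref{oneslice} and $N_\psi$, and using \eqref{sums}, we find that the total error at $g$ is
\[
\ll\frac{N_\psi Y^{4+\epsilon}}{q^4m}\sum_\Lambda\|\ell_1\|^{-2}\ll\fm(\psi)Y^{4+\epsilon}\tau.
\]
Its integral against $dg$ over $\tau\ll Y^{1/2}$ is $O(\fm(\psi)Y^{4+\epsilon})$.

\medskip\noindent\textbf{Step 3: Summing the slices.} Let $W(a):=\int\Phi(f)\,db\,dc\,dd\,de$. It has compact support. It has bounded variation, since $\Phi$ has boundedly many jumps on any line. The main terms of Step 2 add up to $Y^4\tau^2\sum_{a\neq0}\nu_a(\psi)W(a\tau^2/Y)$. For $z>0$, put
\[
\Theta(z):=\sum_{a\neq0}\nu_a(\psi)W(a/z)-\nu(\psi)z\int W.
\]
For a single coset, $\nu_a$ vanishes off an arithmetic progression, and on it equals $[V(\Z)^0:L^0]^{-1}\leq\delta^2/(q^4m^3)$. Comparing a Riemann sum with its integral and using \eqref{sums}, we get $\Theta(z)\ll\fm(\psi)m^\epsilon$, uniformly in $z$. The domain $\FF$ agrees with the strip $|u|\leq\frac12$, $\tau>0$ once $\tau\geq1$. Hence
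\[
\cI(\psi,Y)=M_{5/6}(\psi)Y^5+\pi Y^4\int_0^\infty\Theta(Y/\tau^2)\,d\tau+O\bigl(\fm(\psi)Y^{4+\epsilon}\bigr).
\]
The middle term is $\frac\pi2Y^{9/2}\int_0^\infty\Theta(z)z^{-3/2}dz$. For $\Re s>1$ we have
\[
\int_0^\infty\sum_{a\neq0}\nu_a(\psi)W(a/z)\,z^{-s-1}dz=\sum_\pm\mathcal D^\pm(\psi,s)\int_0^\infty W(\pm a)a^{s-1}da.
\]
Splitting the integral at $z=1$ shows that the left side continues to $\int_0^\infty\Theta(z)z^{-s-1}dz$ in $0<\Re s<1$. Taking $s=\frac12$ completes the proof.
\end{proof}

\section{Uniformity estimates}\label{s:unif}

In this section we bound the number of rational orbits of large index. For a cubic field $K$, let $1,s_1,s_2$ be the successive minima of $\cO_K$, and put $\sk(K):=s_2/s_1$. We use the following result of Shankar, Shankar and Wang \cite[\S4]{SSW}.

\begin{theorem}\label{ssw}
For $Q,Z\geq1$, the sum of $|\Cl(K)[2]|$ over cubic fields with $Q\leq|\Disc(K)|<2Q$ and $\sk(K)\geq Z$ is $O(Q^{1+\epsilon}/Z)$.
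\end{theorem}

The next lemma is the usual bound from $2$-descent; compare \cite{BK}.

\begin{lemma}\label{descent}
Fix integers $I,J$ with $0<|\Delta|\ll X$, and let $K=\Q[t]/(t^3-3It-J)$. Then $O(X^\epsilon|\Cl(K)[2]|)$ of the $G(\Q)$-orbits with these invariants meet $V(\Z)$. The curves in $\EE_X^\pm$ with $E(\Q)[2]\neq0$ have $O(Y^{3+\epsilon})$ Selmer elements in total.
\end{lemma}

\begin{proof}
The orbits inject into $H^1(\Q,E[2])\subset K^\times/K^{\times2}$. At $p\nmid6\Delta$, an integral form has smooth reduction, so its class is unramified. The classes with even valuation at all primes not dividing $6\Delta$ number $O(X^\epsilon|\Cl(K)[2]|)$. If $K$ is not a field, genus theory gives $|\Cl(K)[2]|\ll X^\epsilon$. Finally, a reducible $x^3+Ax+B$ is determined by $A\ll Y^2$ and an integer root of size $O(Y)$.
\end{proof}

For $f\in V(\Z)$ with $\Delta(f)\neq0$, put $\rho(f):=\prod_pp^{\mu_p(f)}$.

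\begin{proposition}\label{tail}
The sum of $\rho(f)$, over $G(\Q)$-classes of $f\in V(\Z)$ with $R_f$ irreducible, $H(E_f)<X$ and $\ind(f)\geq M$, is $O(Y^{5+\epsilon}/M)$.
\end{proposition}

\begin{proof}
The field $K$ defined by $R_f$ has $|\Disc(K)|\ll Y^6/M^2$. Put $\rho=\rho(f)$. Then $\rho^2\mid I$ and $\rho^3\mid J$, so $\rho\ll Y$. A root $\xi$ of $t^3-3\rho^{-2}It-\rho^{-3}J$ is a nonzero element of $\cO_K$ of trace zero and length $O(Y/\rho)$. The pair $(\rho,\xi)$ determines $I$ and $J$.

Restrict to dyadic ranges $|\Disc(K)|\asymp Q$ and $\sk(K)\asymp Z$. Then $s_1^2\asymp Q^{1/2}/Z$. The trace zero lattice has rank $2$ and its nonzero vectors have length $\gg s_1$. So each $K$ has $O(Y^2\rho^{-2}ZQ^{-1/2})$ possible $\xi$. By Lemma \ref{descent} and Theorem \ref{ssw}, these ranges contribute
\[
\ll Y^\epsilon\sum_{\rho\ll Y}\rho\cdot\frac{Y^2Z}{\rho^2Q^{1/2}}\cdot\frac QZ\ll Y^{2+\epsilon}Q^{1/2}\ll\frac{Y^{5+\epsilon}}M.
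\]
There are $O(\log^2Y)$ pairs of ranges.
\end{proof}

Every element of $\Sel_2(E)$ has an integral representative $f$, and $\ind(f)=2^6\ind(E)$. So Theorem \ref{T3} follows.

\section{Proofs of the main results}\label{s:proofs}

\subsection{Computing the primary and secondary constants}

\begin{proposition}\label{constants}
We have $\sum_\psi M_{5/6}(\psi)=2\prod_v\Vol(\Sigma_v)$ and $\sum_\psi M_{3/4}(\psi)=C(\Sigma)$. Both sums converge absolutely, as does the expression defining $C(\Sigma)$.
\end{proposition}

\begin{proof}
Put $\phi_p:=\sum_{\psi\in\cB_p}\psi$. By Theorem \ref{param} and Proposition \ref{blocks}(a),
\[
\int\Phi=|\cJ/2|_\infty\Vol(\Sigma_\infty),\qquad\int\phi_p=|\cJ/2|_p(1-p^{-2})\Vol(\Sigma_p).
\]
The first identity follows from the product formula.

For the second, define
\[
Z_p(\psi_p,D,s):=\frac1{1-p^{-1}}\int\psi_p(f)(D,a)_p|a|_p^{s-1}df,\qquad Z_\infty(D):=\int\Phi(f)(D,a)_\infty|a|^{-1/2}df.
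\]
Invariance of $\psi$ under the matrices ${\rm diag}(w,1)$ shows that $w\mapsto\nu_{aw}(\psi)$ is a function on $\widehat\Z^\times/\widehat\Z^{\times2}$. The characters of this group are $w\mapsto\prod_p(D,w)_p$. Fourier inversion at $w=\pm1$ gives
\[
\mathcal D^\pm(\psi,s)=\sum_D(D,\pm1)_\infty\prod_pZ_p(\psi_p,D,s)\qquad(\Re s>1).
\]
For $p\nmid n$, the factor $Z_p$ is $0$ if $p\mid D$, and is $(1-\chi_D(p)p^{-s})^{-1}$ otherwise. So only $D\mid8n$ occur, and analytic continuation yields
\begin{equation}\label{M34}
M_{3/4}(\psi)=\frac12\sum_D\pi Z_\infty(D)L(\tfrac12,\chi_D)\prod_p\bigl(1-\chi_D(p)p^{-1/2}\bigr)Z_p(\psi_p,D,\tfrac12).
\end{equation}

Let $\psi_p$ have type $(k,j)$. In the notation of Step 1 above, the mean of $|a|_p^{-1/2}$ on a coset of $p^jL_\Lambda$ is at most $2p^{j/2}\delta$, and $\sum_\Lambda\delta\leq(k+1)p^k$. Hence
\[
\int|\psi_p(f)|\,|a|_p^{-1/2}df\leq2(k+1)N_{\psi_p}p^{-2k-9j/2}\ll\fm(\psi_p)p^{-(k+j)/2}.
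\]
By the convexity bound for $L(\frac12,\chi_D)$, the terms of \eqref{M34} have total size $O(\fm(\psi)n^{-1/4+\epsilon})$. In view of \eqref{mass}, we may sum over $\psi$ and rearrange. The effect is to replace $\psi_p$ by $\phi_p$ in \eqref{M34}.

It remains to identify the local factors. For $F=\Q_v$, the integral
\[
P_v(f):=\int_F(D,f(x,1))_v\,|f(x,1)|_v^{-1/2}dx
\]
is $G(F)$-invariant. The mean of $(D,a)_v|a|_v^{-1/2}$ over the orbit of $f$ under $\SO_2(\R)$, respectively $G(\Z_p)$, is $P_\infty(f)/\pi$, respectively $P_p(f)/(1+p^{-1})$. By Theorem \ref{param}(d), both $\pi Z_\infty(D)$ and $Z_p(\phi_p,D,\frac12)$ are therefore given by
\begin{equation}\label{localZ}
|\cJ|_v\int_{\Sigma_v}\frac1{|E(F)[2]|}\sum_fP_v(f)\,dA\,dB,
\end{equation}
where $E=E_{AB}$ and $f$ runs over the soluble orbits with $E_f=E$.

Split $P_v(f)$ according to the square class $\eta$ of $f(x,1)$. The curve $z^2=\eta f(x,1)$ is a torsor under $E^\eta$, and $dx/z$ corresponds to $\pm dx/2y$; this can be checked over $\overline F$ on the form $4y(x^3+\eta^2Axy^2+\eta^3By^3)$. So the class $\eta$ contributes
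\[
\frac12(D,\eta)_v|\eta|_v^{1/2}\int_{E^\eta(F)}\Bigl|\frac{dx}{2y}\Bigr|_v
\]
if $\eta f$ is soluble, and $0$ otherwise. The forms $f$ and $\eta f$ define the same class in $H^1(F,E[2])=H^1(F,E^\eta[2])$. By \cite[Proposition 7]{Kramer}, or \cite[Lemma 2.9]{MR}, the Kummer images of $E(F)$ and $E^\eta(F)$ intersect in the image of $N_\eta$. So the number of soluble orbits $f$ with $\eta f$ soluble is
\[
[N_\eta:2E^\eta(F)]=\frac{|E(F)[2]|}{|2|_v\,[E^\eta(F):N_\eta]}.
\]
Thus \eqref{localZ} equals $|\cJ/2|_v\lambda_v(D)$, and the product formula finishes the proof.
\end{proof}

\subsection{Summing over blocks}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $N(Y)$ be the sum of $|\Sel_2(E)|-1$ over $\EE_X(\Sigma)$. By Theorem \ref{param}, Lemma \ref{descent} and Proposition \ref{blocks}(a),
\[
N(Y)=\sum_f\varphi_\infty(f/Y)\sum_\psi\Orb(\psi,f)+O(Y^{3+\epsilon}),
\]
where $f$ runs over the $G(\Q)$-classes of generic integral forms. Let $Y\leq M\leq2Y$. A block with $n(\psi)>M$ contributes only if $\ind(f)\geq M/C$. Lemma \ref{width} and Proposition \ref{blocks} give $\sum_\psi\Orb(|\psi|,f)\ll Y^\epsilon\rho(f)$. So, by Proposition \ref{tail}, these blocks contribute $O(Y^{4+\epsilon})$ in total. Using \eqref{unfold} and Lemma \ref{nongen} for the others, we obtain
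\[
N(Y)=\sum_{n(\psi)\leq M}\cI(\psi,Y)+O(Y^{4+\epsilon}).
\]
Now apply Proposition \ref{count}. By \eqref{mass}, its errors add up to $O(Y^{4+\epsilon})$, and the sum of primary terms may be completed at the same cost. With $C_M:=\sum_{n(\psi)\leq M}M_{3/4}(\psi)$, this gives
\[
N(Y)=2Y^5\prod_v\Vol(\Sigma_v)+C_MY^{9/2}+O(Y^{4+\epsilon}).
\]
Comparing $M=Y$ with $M=2Y$ shows that $C_{2Y}-C_Y\ll Y^{-1/2+\epsilon}$ for all large $Y$. By Proposition \ref{constants}, $C_M$ tends to $C(\Sigma)$. A dyadic sum then gives $C_Y=C(\Sigma)+O(Y^{-1/2+\epsilon})$. Finally, $\#\EE_X(\Sigma)=Y^5\prod_v\Vol(\Sigma_v)+O(Y^3)$ by M\"obius inversion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take every $\Sigma_p$ as large as possible. Proposition \ref{euler} below gives
\[
\bigl(1-\chi_D(p)p^{-1/2}\bigr)\lambda_p(D)=(1-p^{-9})\kappa_p(D).
\]
Over $\R$, the group $N_{-1}$ is the identity component of $E_{A,-B}(\R)$, and $\Sigma_\infty^\pm$ is stable under $B\mapsto-B$. Hence $\lambda_\infty(D)$ is $\frac12(1+\frac12\,{\rm sgn}\,D)\Omega^+$ for positive discriminants, and $\frac12(1+{\rm sgn}\,D)\Omega^-$ for negative ones. Substitute these values in Theorem \ref{T4}.
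\end{proof}

\subsection{Determining the sign}

\begin{proof}[Proof of Theorem \ref{T1}]
The asymptotic formula is a case of Theorem \ref{T4}. Put $w_D=1$ for $D>0$ and $w_D=\frac13$ for $D<0$. By Theorem \ref{T2}, it suffices to show that the term $D=1$ of
\[
\sum_Dw_DL(\tfrac12,\chi_D)\prod_p\kappa_p(D)
\]
is negative and exceeds in size the sum of the absolute values of all other terms.

Let $\kappa_p^\pm$ be the value of $\kappa_p(D)$ when $\chi_D(p)=\pm1$. For odd $p$ and $r=1/p$,
\[
\kappa_p^\pm=1-r^2-\alpha_p+r\beta_p\mp r^{1/2}(\beta_p-\alpha_p).
\]
For $p\geq5$, the definitions and the inequality $(1+r)^{-2}\leq1-2r+3r^2$ give
\[
0<\alpha_p\leq\tfrac12r^2(1-\tfrac r2),\qquad0\leq\beta_p-\alpha_p\leq\tfrac12r^4,\qquad\kappa_p^+\geq1-2r^2\geq1-\tfrac r2.
\]
For $p=3$ we have $0<\alpha_3<0.04$ and $0.8595<\kappa_3^+<\kappa_3^-<0.8724$. It follows that $\Pi:=\prod_{p>2}\kappa_p^+$ is positive, that $\prod_{p>2}\kappa_p^-/\kappa_p^+<1.02$, and that $\alpha_p/\kappa_p^+\leq1/(2p^2)$ for all odd $p$. So
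\begin{equation}\label{odd}
0<\prod_{p>2}\kappa_p(D)\leq1.02\,\Pi\prod_{p\mid D,\ p>2}\frac1{2p^2}.
\end{equation}
At $2$ we have $1.024<\kappa_2^+<\kappa_2^-<1.67$. Also $0<\kappa_2(D)<0.457$ if $4\parallel D$, and $0<\kappa_2(D)<0.153$ if $8\mid D$. Since $\zeta(\frac12)<-1.46$, the term $D=1$ is less than $-1.49\,\Pi$.

By partial summation, $|L(\frac12,\chi_D)|$ is at most the largest absolute value of a partial sum of $\chi_D$. This is $1,1,2$ for $D=-4,8,-8$. So the sum of $w_D|L(\frac12,\chi_D)|\kappa_2(D)$ over these three $D$ is less than $0.41$.

For the other $D$ we use the standard expansion in incomplete gamma functions,
\[
L(\tfrac12,\chi_D)=2\sum_{n\geq1}\frac{\chi_D(n)}{\sqrt n}\,\frac{\Gamma(s_0,\pi n^2/|D|)}{\Gamma(s_0)},
\]
where $s_0=\frac14$ for $D>0$ and $s_0=\frac34$ for $D<0$. Comparison with an integral bounds this by $4(|D|/\pi)^{1/4}\Gamma(s_0+\frac14)/\Gamma(s_0)$. So $w_D|L(\frac12,\chi_D)|$ is at most $1.47|D|^{1/4}$ for $D>0$, and at most $0.82|D|^{1/4}$ for $D<0$. Each odd squarefree $m>1$ is the odd part of four discriminants: one with $|D|=m$, one with $|D|=4m$, and $\pm8m$. Over these, the sum of $w_D|L(\frac12,\chi_D)|\kappa_2(D)$ is at most
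\[
\bigl(1.47\cdot1.67+1.47\cdot4^{1/4}\cdot0.457+2.29\cdot8^{1/4}\cdot0.153\bigr)m^{1/4}<4m^{1/4}.
\]
Moreover, $\sum_{p>2}p^{-7/4}\leq3^{-7/4}+5^{-7/4}+7^{-7/4}+\frac12\int_{10}^\infty x^{-7/4}dx<0.36$, and so
\[
\sum_{m>1}m^{1/4}\prod_{p\mid m}\frac1{2p^2}=\prod_{p>2}\bigl(1+\tfrac12p^{-7/4}\bigr)-1<e^{0.18}-1<0.2.
\]
By \eqref{odd}, the terms with $D\neq1$ have total size less than $1.02\,(0.41+4\cdot0.2)\,\Pi<1.24\,\Pi$. This proves the theorem.
\end{proof}

\appendix
\section{Computations of the secondary local densities}

\begin{proposition}\label{euler}
If $\Sigma_p=\Z_p^2\setminus(p^4\Z_p\times p^6\Z_p)$, then $(1-\chi_D(p)p^{-1/2})\lambda_p(D)=(1-p^{-9})\kappa_p(D)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Ratios of volumes.} Put $r=1/p$. Let $E$ be given by a Weierstrass equation over $\Z_p$, with its usual differential $\omega$. For a finite extension $K/\Q_p$, put $U_K:=\int_{E(K)}|\omega|_K$, where $\cO_K$ has volume $1$, and write $U=U_{\Q_p}$. If the equation is minimal over $K$, then $U_K$ is the Tamagawa number times the number of smooth points of the reduction, divided by the size of the residue field \cite{Tate}.

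Clearly $\varpi_1(E)=U$. For a quadratic extension $K=\Q_p(\sqrt\eta)$ we have (compare \cite{KT})
\begin{equation}\label{ratio}
\varpi_\eta(E)=|\Disc(K)|_p^{1/2}\,U_K/U.
\end{equation}
Indeed, identify $E^\eta$ with $E$ over $K$. The trace map becomes $P\mapsto P-\overline P$, with kernel $E(\Q_p)$, and on the Lie algebra it sends $s+s'\sqrt\eta$ to $2s'\sqrt\eta$. So $U\varpi_\eta(E)$ is the volume of $E(K)$ for the measure $|4\eta|_p^{1/2}ds\,ds'$. This measure gives $\cO_K$ the volume $|\Disc(K)|_p^{1/2}$.

\medskip\noindent\textbf{Step 2: The table.} Consider general equations, with $(a_1,a_2,a_3,a_4,a_6)\in\Z_p^5$. Tate's algorithm moves the minimal equations of each type, by measure-preserving translations, onto a standard set. These sets and the densities of the types are given in \cite[\S2]{CS} and recalled in Table \ref{tab}. In each additive row, the algorithm also requires a residual coefficient to be nonzero, or a residual polynomial to be separable. For ${\rm I}_m^*$ with $m\geq1$, the valuations are at least $(1,1,k+1,k+2,2k+2)$ if $m=2k-1$, and at least $(1,1,k+2,k+2,2k+3)$ if $m=2k$, with $p\parallel a_2$.

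\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Type&Valuations $\geq$&Density$/(1-r)$&$U$&$U_K$, unramified&Mean $U_K$, ramified\\
\hline\hline
${\rm I}_0$&&$1$&$r(p+1-t)$&$r^2((p+1)^2-t^2)$&$r(p+1-t)$\\
${\rm I}_m$ split&&$\frac12(1-r)r^m$&$(1-r)m$&$(1-r^2)m$&$2(1-r)m$\\
${\rm I}_m$ nonsplit&&$\frac12(1-r)r^m$&$(1+r)\gcd(m,2)$&$(1-r^2)m$&$2(1+r)$\\
\hline
II&$1,1,1,1,1$&$r^2$&$1$&$1$&$2$\\
III&$1,1,1,1,2$&$r^3$&$2$&$2$&$3$\\
IV&$1,1,1,2,2$&$r^4$&$1,3$&$3,3$&$1,3$\\
${\rm I}_0^*$&$1,1,2,2,3$&$r^5$&$1,2,4$&$1,4,4$&$p+1$\\
${\rm I}_m^*$&see text&$(1-r)r^{m+5}$&$2,4$&$4,4$&$m(p-1)+p+1$\\
${\rm IV}^*$&$1,2,2,3,4$&$r^7$&$1,3$&$3,3$&$p,3p$\\
${\rm III}^*$&$1,2,3,3,5$&$r^8$&$2$&$2$&$3p$\\
${\rm II}^*$&$1,2,3,4,5$&$r^9$&$1$&$1$&$2p$\\
\hline
\end{tabular}
\caption{Volumes over $\Q_p$ and its quadratic extensions}\label{tab}
\end{table}

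Here $t$ is the trace of Frobenius, which has mean $0$. Where two values of $U$ are listed, they correspond to an irreducible or a split residual quadratic, and are equally likely. For ${\rm I}_0^*$, the residual cubic has $0$, $1$ or $3$ roots, in proportions $\frac{1+r}3$, $\frac12$, $\frac{1-2r}6$. Factoring the same polynomials over $\F_{p^2}$ gives the unramified column.

The last column is the mean of $U_K$ given the type and $U$, for a fixed ramified $K$ with uniformizer $\pi$ and valuation $v$. Over $K$ all valuations double. In the starred rows we rescale $a_i$ by $\pi^{-i}$, which contributes a factor $p$. For every $p$, the type ${\rm I}_m$ becomes ${\rm I}_{2m}$, and IV and ${\rm IV}^*$ are exchanged, in each case with the same splitting.

Let $p$ be odd. Then II and ${\rm II}^*$ become IV and ${\rm IV}^*$, with Tamagawa number $1$ or $3$ equally often. The types III and ${\rm III}^*$ become ${\rm I}_0^*$, with Tamagawa number $2$ or $4$ equally often. The type ${\rm I}_0^*$ acquires good reduction, and twisting the residual cubic shows that the trace has mean $0$ for each value of $U$. The type ${\rm I}_m^*$ becomes ${\rm I}_{2m}$, which is split if and only if $a_2/\pi^2$ is a square. This happens half the time, independently of $U$. These facts give the last column.

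\medskip\noindent\textbf{Step 3: The remaining entries for $p=2$.} Let $\cW(x,y)$ be the Weierstrass polynomial over $K$, rescaled in the starred rows. We cover the points by boxes, that is, cosets of $\pi^i\cO_K\times\pi^j\cO_K$ on which $v(\cW)\geq l$. By Fubini's theorem, a box has mean contribution $2^{l-i-j}$ to the volume in either of two cases.
\begin{itemize}
\item Hensel's lemma applies: $\pi^{-l}\cW$ reduces to a nonconstant linear function of the coordinates of the box.
\item At each point of the box, varying two of the $a_\bullet$, without changing the row or the residual data, changes $\cW$ by $\Z_2\xi+\Z_2\xi'$ with $v(\xi)=l$ and $v(\xi')=l+1$. Then $\cW$ is equidistributed in $\pi^l\cO_K$.
\end{itemize}
For II, ${\rm II}^*$, III and ${\rm III}^*$, the points with smooth reduction contribute $1$. Comparing the valuations of the monomials puts all other points in the following boxes, each of which contributes $1$.
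\[
\begin{array}{l|l|c|l}
\text{Type}&\text{Box}&(i,j,l)&\text{Reason}\\\hline
{\rm II}&v(x)\geq1,\ v(y)=1&(1,2,3)&\text{vary }a_3,a_6\\
{\rm II}^*&v(x)\geq2,\ v(y)=2&(2,3,5)&\text{vary }a_3,a_6\\
{\rm III},\ {\rm III}^*&v(x)=1,\ v(y)\geq2&(2,2,4)&\text{vary }a_6,a_4\\
{\rm III},\ {\rm III}^*&v(x)\geq2,\ v(y)\geq2&(2,2,4)&\text{Hensel}
\end{array}
\]
For ${\rm I}_m^*$ with $m\geq0$, the nonintegral points contribute $\frac12$. The integral points lie in $m+2$ boxes with $(i,j,l)=(h+1,h+1,2h+1)$. There is one with $v(x)=h$ for each $0\leq h<m$, and there are two with $h=m$ and $v(x),v(y)\geq m$. Hensel's lemma applies if $v(y)>h$, or if $h=m$ is odd. Otherwise we vary $a_1,a_2$ when $h<m$, and $a_3,a_6$ when $h=m$. Each box contributes $\frac12$. With the factor $2$ from rescaling, the mean of $U_K$ is $m+3$. So the table holds for $p=2$ as well.

\medskip\noindent\textbf{Step 4: Integration.} We integrate the triple consisting of $U$, the unramified ratio $U_K/U$, and the ramified ratio $U_K/U$. By the table, the good, multiplicative and minimal additive equations contribute, respectively,
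\begin{align*}
\mathbf g&=(1-r)\,\bigl(1+r,\ 1+r,\ 1\bigr),\\
\mathbf m&=(1-r)\Bigl(r+r^2,\ \ r+\frac{r^2}2-\frac{r^2}{2(1+r)^2},\ \ 2r-\frac{r^2}{2(1+r)}\Bigr),\\
\mathbf a&=(1-r)\Bigl(r^2+2(r^3+\dots+r^8)+r^9,\ \ r^2+r^3+2r^4+\tfrac32(r^5+r^6)+2r^7+r^8+r^9,\\
&\hspace{5.2cm}2r^2+\tfrac32r^3+\tfrac{13}8(r^4+r^5+r^6)+\tfrac32r^7+2r^8\Bigr).
\end{align*}
Nonminimal equations have density $r^{10}$, and each step away from minimality multiplies the triple by $p$. So the integral over all equations is $\mathbf t=(\mathbf g+\mathbf m+\mathbf a)/(1-r^9)$.

Completing the square and the cube preserves $\omega$. For $p\geq5$ it carries the uniform measure to that on $(A,B)\in\Z_p^2$. For $p=3$ the same holds after restricting to $3\mid a_1^2+4a_2$. This set has measure $\frac13$; it consists of all equations with cuspidal reduction, and of good equations, which correspond to $3\nmid A$ and have mean trace $0$. For $p=2$ we restrict to $2\mid a_1,a_3$, which has measure $\frac14$ and is exactly the set with cuspidal reduction. Hence the integral over $\Z_p^2$ is
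\[
\mathbf t\quad(p\geq5),\qquad\mathbf g+3(\mathbf t-\mathbf g-\mathbf m)\quad(p=3),\qquad4(\mathbf t-\mathbf g-\mathbf m)\quad(p=2).
\]
In each case this equals $(1+r,\ 1+r-2\alpha_p,\ 1+r-\beta_p)$. Restricting to $\Sigma_p$ multiplies it by $1-r^9$.

For odd $p$ there are two ramified quadratic extensions, both of discriminant $p$. For $p=2$ there are two of discriminant $4$ and four of discriminant $8$. Inserting \eqref{ratio} in the definition of $\lambda_p(D)$ and summing the Hilbert symbols gives the four cases of $\kappa_p(D)$.
\end{proof}

\end{document}
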